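\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\sh}{\mathcal{H}^{\mathrm{st}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Lf}{L^{\mathrm{f}}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bu}{\mathbf{u}}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\DMT}{DMT}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CE}{CE}
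\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\OS}{OS}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\Spec}{Spec}

\title[The stable hull of mixed Tate motives]{The stable hull of mixed Tate motives in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, over every field of positive characteristic, the stable $\infty$-category of rational Tate motives is the stable hull of the exact $\infty$-category of mixed Tate motives. This is the $K(\pi,1)$-conjecture of Beilinson and Bloch--Kriz, in the form which does not presuppose Beilinson--Soul\'e vanishing. We also prove that the motivic Lie coalgebra of such a field is spanned by multiple polylogarithms and is cofree modulo weight one, and that all relations between these polylogarithms come from functional equations.
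\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a field. The Tate objects $\Q(n)$ generate a stable subcategory $\DMT(F)$ of the $\infty$-category of rational motives over $F$, and $\Hom(\Q,\Q(n)[i])$ is the Adams eigenspace $K^{(n)}_{2n-i}(F)$ in rational $K$-theory. The iterated extensions of the objects $\Q(n)$ are the \emph{mixed Tate motives}; they span a full subcategory $\MT(F)$.

\begin{theorem*}[\cite{Levine}]
Suppose that $F$ satisfies Beilinson--Soul\'e vanishing, that is, $\Hom(\Q,\Q(n)[i])=0$ for $n>0$ and $i\le 0$. Then $\MT(F)$ is the heart of a bounded t-structure on $\DMT(F)$.
\end{theorem*}

Beilinson conjectured that $\DMT(F)$ is moreover the derived category of this heart \cite[5.10.D]{Beilinson}. Bloch and Kriz \cite{BK} called this the \emph{$K(\pi,1)$-conjecture}. Positselski \cite{Positselski} separated it from the vanishing conjecture: his \emph{silly filtration conjecture} asks that every map $x\to y[i]$, with $x,y\in\MT(F)$ and $i\geq 2$, be a composite of maps of degree one.

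The stable hull of Klemenc \cite{Klemenc} turns this into a statement about a functor. Without any hypothesis, $\MT(F)$ is an exact $\infty$-category in the sense of Barwick \cite{Barwick}, so its inclusion extends to an exact functor
\[
\sh(\MT(F))\longrightarrow\DMT(F).
\]
Our main result, proved in Section~\ref{sec:main}, settles the conjecture in positive characteristic.

\begin{theorem}\label{thm:hull}
For every field $F$ of positive characteristic, this functor is an equivalence.
\end{theorem}

We prove it together with a description of the motivic Lie coalgebra $L(F)=\bigoplus_{n\ge1}L_n(F)$. This coalgebra contains the \emph{correlators} $\Cor(x_0,\dots,x_n)$, $x_i\in F$, which are the cyclically symmetric form of multiple polylogarithms.

\begin{theorem}\label{thm:free}
For every field $F$ of positive characteristic,
\begin{enumerate}
\item $L(F)$ is spanned by correlators and
\item the Lie coalgebra $L(F)/L_1(F)$ is cofree.
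\end{enumerate}
\end{theorem}

These are Goncharov's universality conjecture \cite{GonICM} and the cofreeness part of his freeness conjecture \cite{GonConf}, \cite[Conj.~7.6]{GonMP}. The relations can be described as well. Let $\Lf(F)$ be the space of formal correlators modulo functional equations in one variable (Definition~\ref{def:formal}, following \cite{GonICM,CMRR}), and let $\bar F$ be an algebraic closure of $F$.

\begin{theorem}\label{thm:rel}
For every field $F$ of positive characteristic, the map $L(F)\to L(\bar F)$ factors as $L(F)\twoheadrightarrow\Lf(F)\to L(\bar F)$, compatibly with correlators. The first map is an isomorphism if $F=\bar F$ or if $\bar F$ satisfies Beilinson--Soul\'e vanishing.
\end{theorem}

The $K(\pi,1)$-conjecture holds for finite and global fields, because their motivic cohomology vanishes above degree one. Kupers, Rudenko and Sierra recently determined $L(F)$ for number fields and for fields of transcendence degree one over a finite field \cite{KRS2}. For general fields, polylogarithmic descriptions of $K^{(n)}_{2n-i}(F)$ were available in weight $n\le3$ and in the degrees $i=n$ and $i=n-1$; see \cite{KRS1,Bolbachan} and the references there.

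Our proof has two halves. The first uses Rognes' rank filtration \cite{Rognes} and the computation of its layers in \cite{GKRW,KRS1}. We combine these with the vanishing of the $n$-th Chern class in rank less than $n$, equivariantly for tensoring with lines. This controls indecomposable classes. The second half controls products. It starts from an observation of Rudenko \cite{Rudenko} and of Charlton, Gangl, Radchenko and Rudenko \cite{CGRR}: the leading term of the cobracket of a certain generating series of polylogarithms is deconcatenation. In \cite{CGRR} the coefficients of that series are separated by extracting roots. We separate them by the Frobenius, which needs no field extension, and then apply the Shirshov--Witt theorem. This is the only essential use of the characteristic. We do not prove the conjectures in characteristic zero, nor Beilinson--Soul\'e vanishing, nor that $L(F)/L_1(F)$ is cogenerated by classical polylogarithms.

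\begin{corollary*}
Let $F$ be a field of positive characteristic.
\begin{enumerate}
\item If $F$ satisfies Beilinson--Soul\'e vanishing, then $D^b(\MT(F))\simeq\DMT(F)$.
\item If $\bar F$ does, then $K^{(n)}_{2n-i}(F)$ is the weight $n$ part of the Chevalley--Eilenberg cohomology $H^i(\Lf(F))$, for all $i$ and $n$.
\item If $K^M_*(F)_\Q=K_*(F)_\Q$, as Beilinson and Parshin conjecture, then $K^M_*(F)_\Q$ is a Koszul algebra. This applies to $F=F_0(t)$ for every global function field $F_0$.
\end{enumerate}
\end{corollary*}

\section{Preliminaries}

\subsection{Stable hulls of extension-closed subcategories}

We use the following facts from \cite{Klemenc}. The stable hull $\sh(\E)$ of an exact $\infty$-category $\E$ is the Verdier quotient of a stable $\infty$-category of additive presheaves of spectra, generated by the connective representables $\hat x$, by the \emph{acyclic} objects. The homotopy groups of an acyclic object are \emph{effaceable}: they are cokernels of maps of representables induced by fibrations. The functor $\E\to\sh(\E)$ is fully faithful and is the universal exact functor to a stable $\infty$-category. If $\E$ is an ordinary exact category, then $\sh(\E)\simeq D^b(\E)$.

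\begin{prop}\label{prop:criterion}
Let $\E$ be an extension-closed full additive subcategory which generates a stable $\infty$-category $\D$. Suppose that every map $x\to y[i]$ with $x,y\in\E$ and $i\ge1$ vanishes on some fibration $x'\twoheadrightarrow x$. Then $\sh(\E)\to\D$ is an equivalence.
\end{prop}
\begin{proof}
The same hypothesis holds in $\sh(\E)$. Indeed, represent a map by a roof $\hat x\to Z\leftarrow\hat y[i]$ whose second leg has acyclic cofiber $Q$. As $\pi_0Q$ is effaceable, $\hat x\to Q$ vanishes on a fibration $x'\twoheadrightarrow x$. Then $\hat x'\to Z$ lifts to $\hat y[i]$, and $\Hom(\hat x',\hat y[i])=0$.

The functor is bijective on $\Hom(x,y[i])$ for $i\le0$. For $i\geq1$, a class on either side is the boundary of a class in $\Hom(x'',y[i-1])$, for some exact sequence $x''\rightarrowtail x'\twoheadrightarrow x$. Comparing the long exact sequences gives surjectivity and injectivity by induction on $i$. Both categories are generated by $\E$.
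\end{proof}

\subsection{Weight-graded algebras}

An \emph{algebra} is a commutative dg algebra $A=\bigoplus_{n\ge0}A_n$ over $\Q$ with an additional grading by \emph{weight} and with $A_0=\Q$, up to quasi-isomorphism. Degrees are cohomological and may be negative. Tensor products are derived.

By induction on the weight, $A$ has a minimal model $\Sym W$. The space $W=W(A)$ is the cohomology of the derived indecomposables $\cot(A)$. These are computed by the Harrison complex, which in each weight has a finite filtration whose layers are retracts of $(A_{>0}[1])^{\otimes j}[-1]$. The cohomology of $\Q\otimes_A\Q$ is $\Sym(W[1])$. A map $A\to A'$ has a relative minimal model $A\otimes\Sym U$ with $U=W(A'\otimes_A\Q)$, and there is an exact sequence
\begin{equation}\label{eq:les}
\cdots\to W^i(A)\to W^i(A')\to U^i\to W^{i+1}(A)\to\cdots.
\end{equation}

The quadratic part of the differential makes $L(A):=W^1(A)$ a Lie coalgebra, with cobracket $\delta$. We call $A$ \emph{aspherical} if $W^i(A)=0$ for $i\ge2$. In that case, dividing by $W^{\le0}$ gives a natural map $A\to\CE(L(A))$ to the Chevalley--Eilenberg algebra. Recall that a positively graded Lie coalgebra $L$ is cofree if and only if $H^{\ge2}(\CE(L))=0$.

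\begin{lemma}\label{lem:alg}
\begin{enumerate}
\item If $H^{\ge2}(A)$ vanishes in weights $<n$, then so does $W^{\ge2}(A)$.
\item (Shirshov--Witt.) A graded quotient of a cofree Lie coalgebra is cofree.
\item Let $A$ be aspherical and suppose that $H^{\ge2}(\CE(L(A)))$ vanishes in weights $<n$. Then $H^i(A)_n\cong H^i(\CE(L(A)))_n$ for $i\ge2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the filtration of the Harrison complex.

For (2), let $L\to L'$ be onto. By \eqref{eq:les}, $\CE(L')\simeq\CE(L)\otimes\Sym U$ with $U$ in degree $0$. Filter by the weight of the second factor.

For (3), let $I$ be the ideal of $\Sym W$ generated by $W^{\le0}$. Filter $I_n$ first by the number of factors from $W^{\le0}$ and then by their total weight. Each layer is the tensor product of $\CE(L(A))_m$, for some $m<n$, with a vector space in degrees $\le0$. Hence $H^{\ge2}(I_n)=0$.
\end{proof}

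\begin{prop}\label{prop:aspherical}
Let $A$ be aspherical. Let $\D$ and $\E$ be the stable closure and the extension closure of the weight shifts of $A$ in graded $A$-modules. Then $\sh(\E)\simeq\D$.
\end{prop}
\begin{proof}
Let $y\in\E$. Attach free cells of degree $0$ to $y$ to kill $H^1$, and repeat this countably often. The result $M$ is a filtered colimit of cofibrations $y\rightarrowtail y'$ in $\E$. It is bounded below in weight, $H^1(M)=0$, and $M\otimes_A\Q$ lies in degree $0$.

We claim that $H^{\ge1}(M)=0$. Assume this in weights $<m$. The cofiber of $M_m\to(M\otimes_A\Q)_m$ is an iterated extension of the complexes $M_a\otimes(\Q\otimes_A\Q)_{m-a}$ with $a<m$, so it has no cohomology in positive degrees. Thus $H^{\ge2}(M_m)=0$, which proves the claim.

It follows that $\Hom(x,M[i])=0$ for $x\in\E$ and $i\ge1$. By compactness, each map $x\to y[i]$ is killed by a cofibration $y\rightarrowtail y'$. Duality of $A$-modules preserves $\E$ and exchanges cofibrations with fibrations, so Proposition~\ref{prop:criterion} applies.
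\end{proof}

\subsection{The motivic algebra}\label{sec:motivic}

From now on all rings have characteristic $p>0$. For a connected regular scheme $X$ of finite dimension put $N(X)=\bigoplus_nR\Gamma(X,\Q(n))$. Write $L(X)=L(N(X))$, and let $\g(X)$ be the Lie algebra obtained by dualizing $L(X)$ in each weight. For a field $F$, Morita theory identifies $\MT(F)\subseteq\DMT(F)$ with the pair $\E\subseteq\D$ attached to $N(F)$. We use the following standard facts; see \cite[Sec.~13--16]{CD}.

The functor $N$ is homotopy invariant and commutes with filtered colimits of rings. For a field, $N_1(F)=F^\times_\Q[-1]$. The Chern character is an equivalence of $E_\infty$-rings $K(X)_\Q\simeq\bigoplus_nN_n(X)[2n]$. In particular $N(F)=\Q$ for finite $F$, by Quillen's computation. The Frobenius $\varphi$ acts on $K$-theory as $\psi^p$ \cite{Kratzer}, hence on $H^*(N_n(F))$ as $p^n$. By the filtration of the Harrison complex,
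\begin{equation}\label{eq:frob}
(\varphi-p^n)^n=0\quad\text{on }L_n(F).
\end{equation}

Let $i\colon Z\to X$ be a connected regular divisor, defined near $Z$ by a function $f$, with complement $j\colon U\to X$. By purity, the cofiber of $N(X)\to N(U)$ is the $N(X)$-module $N(Z)$, shifted by one in weight and degree. Moreover, $\bigoplus_nR\Gamma(Z,i^*j_*\Q(n))$ is the free $N(Z)$-algebra on the class of $f$. We obtain a map of Lie coalgebras
\begin{equation}\label{eq:sp}
(\spe,\operatorname{ord}_Z)\colon L(U)\to L(Z)\oplus\Q,
\end{equation}
where $\Q$ has weight one. It is natural in $(X,Z,f)$ and does not depend on $f$ in weights $\ge2$. On $L(X)$, the \emph{specialization} $\spe$ is restriction to $Z$.

\section{The Lie coalgebra of correlators}

\subsection{Correlators}

Correlators are due to Goncharov \cite{GonCor}. We construct them here without assuming any vanishing conjecture.

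Let $R$ be a regular domain, $S\subset R$ a finite set whose nonzero differences are units, and $U=\mathbb{A}^1_R\smallsetminus S$. The $N(R)$-module $N(U)$ is free on $1$ and the classes of $t-a$ for $a\in S$. So $N(U)\otimes_{N(R)}\Q$ is a square-zero algebra, and its minimal model is $\CE(\p_S^*)$, where $\p_S$ is the free Lie algebra on generators $X_a$, $a\in S$, of weight one. Specialization at $\infty$ splits \eqref{eq:les}, and we get an exact sequence
\[
0\to\p_S\to\g(U)\to\g(R)\to0.
\]
Apply \eqref{eq:sp} with $f=t-a$ and with $f=1/t$. For each $a\in S\cup\{\infty\}$ this gives a Lie algebra section $s_a\colon\g(R)\to\g(U)$ whose image commutes with $X_a$, where $X_\infty=-\sum_{a\in S}X_a$. Put $p_a=s_a-s_\infty\colon\g(R)\to\p_S$.

\begin{definition}
For $x_0,\dots,x_n\in S$, the \emph{correlator} $\Cor(x_0,\dots,x_n)\in L_n(R)$ is $\spe_{x_0}z-\spe_\infty z$, where $z\in L_n(U)$ is any lift of the functional ``coefficient of $X_{x_1}\cdots X_{x_n}$'' on $\p_S$. Its value on $\xi\in\g(R)$ is the coefficient of $X_{x_1}\cdots X_{x_n}$ in $p_{x_0}(\xi)$.
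\end{definition}

Correlators are natural in $R$ and independent of $S$. In weight one, $\Cor(a,b)$ is the unit $a-b$ if $a\ne b$, and $\Cor(a,a)=0$.

\begin{prop}\label{prop:cor}
Correlators are cyclically symmetric. For $n\ge2$ they are invariant under affine substitutions and vanish if $n$ of the entries coincide. With indices modulo $n+1$,
\begin{equation}\label{eq:cobracket}
\delta\Cor(x_0,\dots,x_n)=\sum_{j=0}^n\sum_{i=1}^{n-1}\Cor(x_j,\dots,x_{j+i})\wedge\Cor(x_j,x_{j+i+1},\dots,x_{j+n}).
\end{equation}
\end{prop}
\begin{proof}
As $s_a\xi$ commutes with $X_a$,
\begin{equation}\label{eq:special}
[s_\infty\xi,X_a]=X_a\,p_a(\xi)-p_a(\xi)X_a.
\end{equation}
The sum of the left sides over $a\in S$ is zero, which gives cyclic symmetry. Affine invariance follows from the naturality of \eqref{eq:sp}. The word $X_a^n$ does not occur in a Lie polynomial, which gives the vanishing. Finally,
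\[
p_a([\xi,\eta])=[p_a\xi,p_a\eta]+[s_\infty\xi,p_a\eta]-[s_\infty\eta,p_a\xi].
\]
Take $a=x_0$ and extract the coefficient of $X_{x_1}\cdots X_{x_n}$. The first bracket gives the terms $j=0$ of \eqref{eq:cobracket}. By \eqref{eq:special} and cyclic symmetry, the other two give the terms $j\ne0$.
\end{proof}

A term of \eqref{eq:cobracket} cuts the cyclic tuple along a chord from an entry to a gap, and that entry belongs to both pieces. For a field $F$, the correlators therefore span a subcoalgebra $C\subseteq L(F)$ with $C_1=L_1(F)$.

\begin{remark}\label{rem:line}
Let $U=\mathbb{A}^1_F\smallsetminus S$ with $S\subset F$ finite, and let $z\in L_n(U)$. For $a,b\in U(F)$ we have $z(a)-z(b)\in C_n$. This follows from the definition, after adding $a$ and $b$ to $S$.
\end{remark}

\subsection{Cofreeness}

For a word $w$ in $F$ put $I(w)=\Cor(1,w)-\Cor(0,w)$. Let $\by=(x_1,n_1)\cdots(x_r,n_r)$ be a word in the alphabet $F^\times\times\mathbb{Z}_{>0}$. Its \emph{degree} is $d=\sum n_i$. Put $a_i=(x_i\cdots x_r)^{-1}$ and, for $k\geq0$,
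\[
\omega_k(\by)=(-1)^r\,(0^k,a_1,0^{n_1-1},\dots,a_r,0^{n_r-1}),\qquad\Li_k(\by)=I(\omega_k(\by))\in C_{d+k}.
\]
Here $0^k$ denotes $k$ zeros, and $I$ is extended linearly.

The words $\by$ form a basis of the quasi-shuffle Hopf algebra. Its coproduct is deconcatenation. Its product $\by*\by'$ is the sum of all shuffles in which a letter $(x,n)$ of $\by$ may also merge with a letter $(x',n')$ of $\by'$ to give $(xx',n+n')$. It is isomorphic to the shuffle Hopf algebra \cite{Hoffman}, so its Lie coalgebra of indecomposables is cofree. By Proposition~\ref{prop:stuffle} in the appendix, each $\Li_k$ with $k\ge1$ vanishes on products.

\begin{prop}\label{prop:cofree}
The Lie coalgebra $\bar C=C/C_1$ is cofree.
\end{prop}
\begin{proof}
Let $E^k\subseteq\bar C$ be spanned by the correlators $\Cor(0^k,c_0,\dots,c_d)$, that is, by those with a run of $k$ zeros. By translation invariance, $E^1=\bar C$. The filtration is finite in each weight.

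Consider the cuts of such a correlator, where $k\geq1$.
\begin{itemize}
\item Suppose the entry belongs to the run. Then either one piece consists of zeros and vanishes, or the two pieces have runs of total length $k+1$.
\item Suppose the entry is some $c_i$ and the gap is not interior to the run. Then one piece lies in $E^k$ and the other in $E^1$.
\item Otherwise the term is $\Cor(0^{k'},c_i,\dots,c_d)\wedge\Cor(0^{k''},c_0,\dots,c_i)$ with $k',k''\ge1$ and $k'+k''=k$. It vanishes if $i\in\{0,d\}$, and it has filtration $>k$ if $c_i=0$.
\end{itemize}
So the filtration is compatible with $\delta$. Let $G=\bigoplus_{d,k\ge1}G_{d,k}$ be the associated graded Lie coalgebra, where $G_{d,k}=\gr^k_E\bar C_{d+k}$.

The space $G_{d,k}$ is spanned by the correlators above with $c_0\ne0$ and $c_d=1$. Since $\Cor(0,\omega_k(\by))\in E^{k+1}$, it is spanned by the $\Li_k(\by)$ with $\by$ of degree $d$. The list of cuts gives, in $G$,
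\begin{equation}\label{eq:deconc}
\delta\Li_k(\by)=\sum_{\by=\by'\by''}\ \sum_{k'+k''=k}\Li_{k'}(\by'')\wedge\Li_{k''}(\by'),
\end{equation}
with $\by',\by''$ nonempty and $k',k''\ge1$.

Fix $c\ge1$. The components with $k>cd$ form a coideal; let $G^{(c)}$ be the quotient, graded by $d$. By \eqref{eq:deconc} and Proposition~\ref{prop:stuffle}, the assignment
\[
\by\longmapsto-\sum_{k=1}^{cd}\Li_k(\by)
\]
is a map of Lie coalgebras from the indecomposables of the quasi-shuffle algebra to $G^{(c)}$.

This map is onto. Indeed, its image in degree $d$ is stable under $\varphi$. By \eqref{eq:frob}, $\varphi$ has the single eigenvalue $p^{d+k}$ on $G_{d,k}$. So the projections of $\bigoplus_{k\le cd}G_{d,k}$ onto its summands are polynomials in $\varphi$, and the image contains each $\Li_k(\by)$.

By Lemma~\ref{lem:alg}(2), $H^{\ge2}(\CE(G^{(c)}))=0$. As $G^{(c)}$ agrees with $G$ in weights $\le c$, the same vanishing holds for $G$, and hence for $\bar C$.
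\end{proof}

\section{The rank filtration}

For a domain $R$, let $M(R)$ be the $\Gamma$-space of finitely generated free $R$-modules under direct sum, and let $\K(R)$ be the rationalization of the associated spectrum. For a field, $\K(F)=K(F)_\Q$. Bounding the total rank by $r$ gives a $\Gamma$-subspace $M_{\le r}$ and an exhaustive filtration $\K_{\le r}$ of $\K$, with layers $\gr_r\K$.

\subsection{The layers}

Over fields the next result is contained in \cite{GKRW,KRS1}, and our argument follows the ideas of \cite{KRS1}; see also \cite{MNP,CRR}. We include a proof because we need the generators to form a family.

\begin{prop}\label{prop:layers}
Let $r\ge2$, let $R_r=\Fp[y_1,\dots,y_r][y_i^{-1},(y_i-y_j)^{-1}]$ and let $Y=\Spec R_r$. There is a class $c\in\pi_{2r-1}\gr_r\K(R_r)$ such that, for every infinite field $F$,
\begin{enumerate}
\item $\gr_r\K(F)$ is $(2r-1)$-connective,
\item the values $c(y)$ at the points $y\in Y(F)$ span $\pi_{2r-1}\gr_r\K(F)$ and
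\item $\sum_{j=1}^rc(y_2,\dots,y_j,y_1,y_{j+1},\dots,y_r)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Reduction to flags.} The rank-graded spectrum $\gr\K(R)$ is the colimit of the desuspended iterated bar constructions of $\bigoplus_rC_*(\GL_r(R);\Q)$, that is, its derived indecomposables. In the first bar construction we may replace direct sum decompositions by flags, since unipotent radicals are locally finite $p$-groups and hence rationally acyclic.

For a free module $V$ of rank $r$, let $T(V)$ be the complex with basis in homological degree $q$ the strict flags $0=V_0\subset\dots\subset V_q=V$ with free subquotients. Direct sum makes $T$ a commutative algebra for Day convolution, and
\[
\gr_r\K(R)[1]\simeq\cot(T)(V)_{h\GL(V)}.
\]
The Harrison complex $\cot(T)(V)$ lies in homological degrees $\le2r-1$. Its top term is spanned by \emph{frames}, meaning ordered decompositions of $V$ into lines, modulo shuffles. Let $\St^\infty_R$ be the module of top cycles. It consists of those top cycles over the fraction field which involve only frames over $R$. We obtain natural maps
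\begin{equation}\label{eq:layers}
H_j(\GL(V);\St^\infty_R)\to\pi_{2r-2+j}\gr_r\K(R).
\end{equation}

\emph{The case of a field.} By the Solomon--Tits theorem, the homology of $T(V)$ is the Steinberg module $\St(V)$ in degree $r$. The sum of the $\St(V')$ over all $V'\subseteq V$ is the Orlik--Solomon algebra of the set of all lines in $V$. For any set $\Sigma$ of lines, the Harrison complex of $\OS(\Sigma)$ splits according to the span of the lines involved. When $\Sigma$ is the set of all lines, its summand of weight $r$ and span $V$ is equivalent to $\cot(T)(V)$.

Let $h\ne0$ be a covector with kernel $H$. Suppose that $(\ell+\ell')\cap H\in\Sigma$ for all distinct $\ell,\ell'\in\Sigma$ not in $H$. Then $\OS(\Sigma)$ is free over the Orlik--Solomon algebra of the lines of $\Sigma$ in $H$, with basis $1$ and the remaining lines \cite{Terao}; infinite $\Sigma$ are filtered unions of finite ones with this property. The quotient algebra is square-zero. By \eqref{eq:les}, the summand of weight $r$ and span $V$ has homology only in the top degree. Moreover, discarding the frames with a line in $H$ identifies this homology with the span of the remaining frames from $\Sigma$, modulo shuffles.

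Take for $\Sigma$ all lines. Then \eqref{eq:layers} is an isomorphism, and $\gr_r\K(F)$ is $(2r-2)$-connective. The module $\St^\infty_F$ is generated by elements $[v_1,\dots,v_r]$, indexed by the bases with $h(v_i)=1$, subject only to the shuffle relations.

Next take for $\Sigma$ the lines through the $v_i$ and the $v_i-v_j$. This shows that $[v_1,\dots,v_r]$ involves only frames made of these vectors, and such frames are unimodular. So $[v_1,\dots,v_r]$ is defined for every basis over every domain, compatibly with ring maps.

\emph{Homology.} Let $G=\GL(V)$, let $D$ be the $\Q$-vector space on the unimodular covectors, and let $J=\ker(D\to\Q)$. Permuting the $v_i$ fixes $h$, so a shuffle relation gives
\begin{equation}\label{eq:zero}
[v_1,\dots,v_r]\otimes[h]=0\quad\text{in }(\St^\infty_R\otimes D)_G.
\end{equation}
Over a field, the restriction of $\St^\infty_F$ to the stabilizer of $h$ is induced from the symmetric group. By Shapiro's lemma and \eqref{eq:zero}, $H_*(G;\St^\infty_F\otimes D)=0$. Hence $H_0(G;\St^\infty_F)=0$, which proves (1), and $H_1(G;\St^\infty_F)\cong(\St^\infty_F\otimes J)_G$.

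The latter group is spanned by the elements
\[
\sigma\otimes([h_1]-[h_0])=\sigma\otimes([h']-[h_0])-\sigma\otimes([h']-[h_1]).
\]
Expand $\sigma$ with respect to $h_0$ in the first term and with respect to $h_1$ in the second. Choose $h'$ to take distinct nonzero values on each basis that occurs. We find that the group is spanned by the elements
\begin{equation}\label{eq:cy}
[v_1,\dots,v_r]\otimes([h']-[h]),\qquad h(v_i)=1,\quad h'(v_i)=y_i,\quad y\in Y(F).
\end{equation}
Such an element depends only on $y$, and these elements satisfy the relation (3).

Finally, form \eqref{eq:cy} over $R_r$. The values $y_i$ and $y_i-y_j$ of $h'$ are units, so the expansion of $[v_1,\dots,v_r]$ with respect to $h'$ involves only bases over $R_r$. By \eqref{eq:zero}, the element \eqref{eq:cy} maps to zero in $(\St^\infty_{R_r}\otimes D)_G$. It therefore comes from $H_1(G;\St^\infty_{R_r})$. Let $c$ be the image of a preimage under \eqref{eq:layers}.
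\end{proof}

\subsection{The Chern character modulo decomposables}

Let $F$ be a field and let $\Lambda$ be the free algebra on $N_1(F)$. Put $\bar N(X)=N(X)\otimes_\Lambda\Q$ for smooth $F$-schemes $X$, and $\bar N=\bar N(F)$. If $\Sym W$ is the minimal model of $N(F)$, then that of $\bar N$ is generated by the $W_n$ with $n\ge2$.

\begin{prop}\label{prop:indec}
Let $F$ be infinite and $n\ge2$. The map $H^i(\bar N)_n\to W^i_n$ is zero for $i\ge2$, and its image lies in $C_n$ for $i=1$.
\end{prop}
\begin{proof}
\emph{Small rank.} Let $R$ be $F$ or $R_n$. Let $A$ be the presheaf $N$ on smooth $R$-schemes, or the presheaf $\bar N$ if $R=F$. Extend $A$ by limits to presheaves of spaces. Call such a presheaf $X$ \emph{small} if $A_0(X)=\Q$ and $\cot(A(R))_n\to\cot(A(X))_n$ is an equivalence. For small $X$, the evaluation map
\[
A_n(X)\to\cot(A(X))_n\to\operatorname{Map}\bigl(X(R),\cot(A(R))_n\bigr)
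\]
factors through the constant maps, naturally in $X$.

If $G$ is a product of groups $\GL_r$ with $r<n$, then $A(BG)$ is the free $A(R)$-algebra on Chern classes of weights $<n$. This follows from the decomposition of the motive of $BG$ into Tate motives. So $BG$ is small.

The values of the $\Gamma$-presheaf $M_{\le n-1}$ are disjoint unions of such $BG$, indexed by tuples of ranks. These tuples form a $\Gamma$-set whose spectrum is the $(n-1)$-st symmetric power of the sphere, which is rationally $\Q$. The spectrum of a $\Gamma$-space is a weighted colimit of the suspension spectra of its values. Apply the factorization above to the map of presheaves $\operatorname{ch}_n\colon\K\to A_n[2n]$. We find that the restriction of
\[
\K(R)\to A_n(R)[2n]\to\cot(A(R))_n[2n]
\]
to $\K_{\le n-1}(R)$ factors canonically through the rank map to $\Q$. So the composite extends to the pushout
\[
\K(R)\sqcup_{\K_{\le n-1}(R)}\Q\ \simeq\ \Q\oplus\K(R)/\K_{\le n-1}(R),
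\]
where the splitting is given by the rank. Let $\theta_R$ be the restriction of this extension to the second summand. It is natural in $R$ and in $A$.

\emph{Twisting by lines.} The group $BF^\times$ of lines over $F$ acts on the presheaf $M$ by tensor product and preserves ranks. The ring $C_*(BF^\times;\Q)$ is free on $F^\times_\Q[1]$. Hence the Chern character identifies its map to $\K(F)$ with $\Lambda\to N(F)$, after shifting weight $m$ by $2m$. Therefore
\[
\K(F)_{hBF^\times}\simeq\bigoplus\nolimits_m\bar N_m[2m],
\]
and the map of presheaves $\K\to\bar N_n[2n]$ is $BF^\times$-invariant. By naturality in $X$, so is the extension just constructed.

A class in $H^i(\bar N)_n$ is thus an element of $\pi_{2n-i}(\K(F)_{hBF^\times})$. For $i\ge1$ its rank is zero, because $\Q\otimes_\Lambda\Q$ lies in cohomological degree $0$. So its image in $W^i_n$ is obtained by applying $\theta_F$ to an element of
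\[
\pi_{2n-i}\bigl((\K(F)/\K_{\le n-1}(F))_{hBF^\times}\bigr).
\]
By Proposition~\ref{prop:layers}, this group vanishes for $i\ge2$ and is spanned by the classes $c(y)$ for $i=1$.

\emph{The bottom classes.} The element $\theta_F(c(y))$ is the value at $y$ of $\theta_{R_n}(c)\in L_n(R_n)$. By Remark~\ref{rem:line}, its class modulo $C_n$ does not change when one coordinate of $y$ changes. As $F$ is infinite, this class is independent of $y\in Y(F)$. By Proposition~\ref{prop:layers}(3), it is zero.
\end{proof}

\section{The stable hull of mixed Tate motives}

\subsection{Asphericity}\label{sec:main}

We can now prove the first two theorems.

\begin{proof}[Proof of Theorems~\ref{thm:hull} and~\ref{thm:free}]
If $F$ is finite, then $N(F)=\Q$, which is aspherical with $L(F)=0$. Let $F$ be infinite. We show by induction on $n\ge2$ that
\[
H^{\ge2}(\bar N)_n=0\qquad\text{and}\qquad L_n(F)=C_n.
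\]
Replace $\bar N$ by its minimal model, and let $A$ be the subalgebra generated in weights $<n$. There is an exact sequence of complexes
\begin{equation}\label{eq:ses}
0\to A_n\to\bar N_n\to W_n\to0.
\end{equation}
By the induction hypothesis and Lemma~\ref{lem:alg}(1), $A$ is aspherical and $L(A)=\bar C_{<n}$. The complex $\CE(\bar C_{<n})$ agrees with $\CE(\bar C)$ in weights $<n$, and in weight $n$ it lacks only the term $C_n$. Proposition~\ref{prop:cofree} and Lemma~\ref{lem:alg}(3) therefore give
\[
H^{\ge3}(A)_n=0,\qquad H^2(A)_n\cong\delta(C_n)\subseteq\textstyle\bigwedge^2\bar C.
\]
Under this identification, the connecting map $L_n(F)=W^1_n\to H^2(A)_n$ of \eqref{eq:ses} is $\delta$. It is onto, even on $C_n$.

Hence $H^i(\bar N)_n\to W^i_n$ is injective for $i\ge2$. This map is zero by Proposition~\ref{prop:indec}, so $H^{\geq2}(\bar N)_n=0$. Furthermore, $L_n(F)$ is the sum of $C_n$ and the image of $H^1(\bar N)_n$, and this image lies in $C_n$ by the same proposition. This completes the induction.

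Theorem~\ref{thm:free} now follows from Proposition~\ref{prop:cofree}. By Lemma~\ref{lem:alg}(1), $\bar N$ is aspherical, and hence so is $N(F)$. Proposition~\ref{prop:aspherical} gives Theorem~\ref{thm:hull}.
\end{proof}

\subsection{Relations between correlators}

For $n\ge2$, let $Z_n(F)$ be the vector space on the tuples in $F^{n+1}$, modulo cyclic rotations, affine substitutions and the tuples with $n$ equal entries. Let $\rho_F\colon Z_n(F)\to L_n(F)$ be the surjection given by correlators.

Let $v$ be a discrete valuation on $F$ with residue field $\kappa$. A tuple is \emph{normalized} if it is integral and its reduction is not constant. Every nonconstant tuple can be normalized by an affine substitution, and reduction then defines $\spe_v\colon Z_n(F)\to Z_n(\kappa)$. By Proposition~\ref{prop:spec}, $\rho$ commutes with specialization.

\begin{definition}\label{def:formal}
Put $\Lf_1(F)=F^\times_\Q$ and, inductively, $\Lf_n(F)=Z_n(F)/\Rel_n(F)$. Here $\Rel_n(F)$ is spanned by the differences $\spe_{t=1}z-\spe_{t=0}z$, for those $z\in Z_n(F(t))$ whose cobracket \eqref{eq:cobracket} vanishes in $\bigwedge^2\Lf(F(t))$.
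\end{definition}

The next lemma uses the filtration by degree from Milnor's computation of $K^M_*(F(t))$ \cite{Milnor}. Well-order the monic irreducible polynomials over $F$ so that the degree is nondecreasing. For such a polynomial $\pi$, let $R_\pi$ be obtained from $F[t]$ by inverting all earlier ones, and let $\kappa=F[t]/\pi$.

\begin{lemma}\label{lem:euclid}
The algebra $N(R_\pi)$ is aspherical, and $N(\kappa)$ has a relative minimal model $N(R_\pi)\otimes\Sym U$ with $U$ in degrees $\le0$.
\end{lemma}
\begin{proof}
Lift the elements of $\kappa$ to polynomials of degree less than $\deg\pi$. Nonzero differences of lifts are units of $R_\pi$, so every correlator over $\kappa$ lifts to $R_\pi$. By Theorem~\ref{thm:free}, $L(R_\pi)\to L(\kappa)$ is onto. As $N(\kappa)$ is aspherical, the first assertion implies the second by \eqref{eq:les}.

The second assertion and purity show that $N(R_\pi[1/\pi])\otimes_{N(R_\pi)}\Q$ has cohomology in degrees $\le1$. By Lemma~\ref{lem:alg}(1) and \eqref{eq:les}, $N(R_\pi[1/\pi])$ is then aspherical. Since $N(F[t])\simeq N(F)$, the lemma follows by transfinite induction.
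\end{proof}

We now obtain relations in weight $n$ from generators in weight $n+1$.

\begin{prop}\label{prop:lift}
Let $K=F(t)$ and let $v$ be the valuation at $\pi$. Then the map $\spe_v\colon\ker\rho_K\to\ker\rho_\kappa$ is onto.
\end{prop}
\begin{proof}
Let $c\in Z_n(\kappa)$ with $\rho_\kappa c=0$. Lift its entries as in Lemma~\ref{lem:euclid}. We obtain $\tilde c\in Z_n(K)$ and an element $\gamma\in L_n(R_\pi)$ which maps to $\rho_K\tilde c$ over $K$ and to zero over $\kappa$. View $v$ as an element of $\g(K)$ of weight one, and let $\partial_v\colon L_{n+1}(K)\to L_n(K)$ be the transpose of $[v,-]$.

We claim that $\rho_K\tilde c$ lies in the image of $\partial_v$. It suffices to show that $\xi(\gamma)=0$ for every $\xi\in\g(K)$ of weight $n$ with $[v,\xi]=0$. The commuting pair $(\xi,v)$ defines a map
\[
N(K)\to\CE(L(K))\to\textstyle\bigwedge(\alpha,\beta)
\]
to the exterior algebra on classes of degree one and of weights $n$ and $1$. It sends the class of $\pi$ to $\beta$. Its restriction to $N(R_\pi)$ factors through $\bigwedge(\alpha)$, as $v$ vanishes on the units of $R_\pi$.

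Pass to the cofibers of $N(R_\pi)\to N(R_\pi[1/\pi])$ and of $\bigwedge(\alpha)\to\bigwedge(\alpha,\beta)$. We get an $N(R_\pi)$-linear map $N(\kappa)\to\bigwedge(\alpha)$ which sends $1$ to $1$. So $\alpha$ is nonzero in the cohomology of
\[
\textstyle N(\kappa)\otimes_{N(R_\pi)}\bigwedge(\alpha)\simeq\bigwedge(\alpha)\otimes\Sym U.
\]
By \eqref{eq:les}, $\gamma$ is the boundary of some $u\in U^0_n$. In weight $n$ and degree one the last algebra is spanned by $\alpha$, so $du=\xi(\gamma)\alpha$ there. Hence $\xi(\gamma)=0$, as claimed.

By Theorem~\ref{thm:free} for $K$, the image of $\partial_v$ is spanned by the elements $\partial_v\Cor(x)$ with $x=(x_0,\dots,x_{n+1})$ normalized. Let $x^{(j)}$ be $x$ with $x_j$ omitted. By \eqref{eq:cobracket}, $\partial_v\Cor(x)$ is the image under $\rho_K$ of
\[
\sum_{j\,:\,x_j\ne x_{j+1}}v(x_j-x_{j+1})\bigl(x^{(j+1)}-x^{(j)}\bigr).
\]
This sum is killed by $\spe_v$, because $x^{(j)}$ and $x^{(j+1)}$ have the same nonconstant reduction whenever $v(x_j-x_{j+1})>0$. Subtracting a combination of such sums from $\tilde c$ gives an element of $\ker\rho_K$ which specializes to $c$.
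\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rel}]
We show by induction on $n$, for all fields at once, that
\[
\ker\rho_F\ \subseteq\ \Rel_n(F)\ \subseteq\ \ker\bigl(Z_n(F)\to L_n(\bar F)\bigr).
\]
The first inclusion in lower weights shows that the cobracket in Definition~\ref{def:formal} is well defined and factors through $\rho_{F(t)}$. So the specializations of any $z\in\ker\rho_{F(t)}$ at the points of $F$ are congruent modulo $\Rel_n(F)$.

Let $c\in\ker\rho_F$. We may assume that $F$ is finitely generated, and we induct on the number of generators. Write $F=F_0(a)$. There is some $z\in\ker\rho_{F_0(t)}$ whose image over $F(t)$ specializes to $c$ at $t=a$. This is clear if $a$ is transcendental, and is Proposition~\ref{prop:lift} otherwise. Thus $c$ is congruent to $\spe_{t=0}z\in\ker\rho_{F_0}$.

It remains to treat $F=\Fp$. For a nonconstant tuple $x$ put $x(t)=tx+(1-t)(0,\dots,0,1)$. By \eqref{eq:frob}, $(\varphi-p^n)^nx(t)$ lies in $\ker\rho_{\Fp(t)}$. Its specializations at $1$ and $0$ are $(1-p^n)^nx$ and $0$. So $\Rel_n(\Fp)=Z_n(\Fp)$, and the first inclusion is proved.

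For the second, let $z\in Z_n(F(t))$ have zero cobracket. By induction, its cobracket vanishes in $\bigwedge^2L(\Omega)$, where $\Omega$ is an algebraic closure of $F(t)$. So its iterated cobracket vanishes in $(\bar F(t)^\times_\Q)^{\otimes n}\subseteq(\Omega^\times_\Q)^{\otimes n}$. The image of $z$ in $L_n(\bar F(t))$ comes from $L_n(\mathbb{A}^1_{\bar F}\smallsetminus S)$ for a finite set $S\subset\bar F$. As $\p_S$ is generated in weight one, this element vanishes on $\p_S$. It therefore lies in $L_n(\bar F)$, and its two specializations agree.

This proves the factorization, and the last assertion for $F=\bar F$. Suppose that $\bar F$ satisfies Beilinson--Soul\'e vanishing. The map $H^*(N(F))\to H^*(N(\bar F))$ is injective by transfers, so both minimal models are generated in degree one. A nonzero element of least weight in the kernel of $L(F)\to L(\bar F)$ would have zero cobracket, contradicting injectivity on $H^1$. Hence $L(F)\to\Lf(F)$ is injective.
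\end{proof}

\begin{proof}[Proof of the Corollary]
For (1), the stable hull of the abelian category $\MT(F)$ is $D^b(\MT(F))$. For (2), we have just seen that $N(F)\simeq\CE(L(F))$ and $L(F)\cong\Lf(F)$.

In (3), the cohomology of $N_n(F)$ lies in degree $n$, so $N(F)\simeq K^M_*(F)_\Q$. The weight $n$ part of $\operatorname{Tor}_i(\Q,\Q)$ over this algebra is that of $H^{n-i}(\Q\otimes_{N(F)}\Q)$, which vanishes for $i<n$ by asphericity. For $F=F_0(t)$, the hypothesis follows from Harder's theorem \cite{Harder} and the localization sequence.
\end{proof}

\appendix
\section*{Appendix. Two identities for correlators}
\setcounter{section}{1}
\setcounter{definition}{0}

Both identities are familiar for Hodge and formal polylogarithms \cite{GonMP,Rudenko,CMRR}. We verify them in $L(F)$.

\begin{prop}\label{prop:spec}
Let $O$ be a discrete valuation ring with fraction field $K$ and residue field $\kappa$. Let $n\ge2$, and let $x_0,\dots,x_n\in O$ have reductions which are not all equal. Then $\spe\Cor(x_0,\dots,x_n)=\Cor(\bar x_0,\dots,\bar x_n)$.
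\end{prop}
\begin{proof}
Let $S=\{x_0,\dots,x_n\}$. Specialization along the closed fiber of $\mathbb{A}^1_O\smallsetminus S$ gives a map $\iota\colon\g(\mathbb{A}^1_\kappa\smallsetminus\bar S)\to\g(\mathbb{A}^1_K\smallsetminus S)$ over $\iota\colon\g(\kappa)\to\g(K)$. Evaluating on units shows that $\iota X_{\bar a}=\sum_{\bar b=\bar a}X_b$.

For $\xi\in\g(\kappa)$ of weight $n$ and $a\in S\cup\{\infty\}$, put $q_a=\iota s_{\bar a}\xi-s_a\iota\xi\in\p_S$. The element $q_\infty$ commutes with $X_\infty$, so it is zero. Hence $p_a(\iota\xi)=\iota p_{\bar a}(\xi)-q_a$.

As $\iota s_{\bar a}\xi$ commutes with $\iota X_{\bar a}$, we have $\sum_{\bar b=\bar a}[X_b,q_b]=0$. So the tensor $\sum_{\bar b=\bar a}X_bq_b$ is cyclically invariant, and $q_a$ involves only letters $X_b$ with $\bar b=\bar a$. In particular, the word $X_{x_1}\cdots X_{x_n}$ does not occur in $q_{x_0}$. Comparing the coefficients of this word gives the result.
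\end{proof}

\begin{prop}\label{prop:stuffle}
For nonempty words $\by,\by'$ and $k\ge1$, we have $\Li_k(\by*\by')=0$.
\end{prop}
\begin{proof}
Let $\tau$ be a variable. A \emph{marked word} is a word in which one letter $(x,n)$ has been replaced by $(\tau x,n)$. Mark a letter of $\by$ and put $z=\Li_k(\by*\by')$. The entries of the correlators involved have the form $c$ or $c/\tau$ with $c\in F$. So $z\in L(U)$ for $U=\mathbb{A}^1_F\smallsetminus S$ and a finite set $S\subset F$.

By Proposition~\ref{prop:spec}, $\spe_{\tau=1}z$ is the element in question. Also $\spe_{\tau=0}z=0$: after scaling by $\tau$, the two correlators in each term $I(w)$ have the same nonconstant reduction. It is therefore enough to show that $z\in L(F)$, that is, that $z$ vanishes on $\p_S\subseteq\g(U)$.

\emph{The differential equation.} Consider the line over $U$ punctured at $0$, $1$ and all the entries. Its sections $s_0$ and $s_1$ give an action $\xi\cdot u=s_0(\xi)u-us_1(\xi)$ of $\g(U)$ on the free associative algebra on these punctures. Write $\langle w,u\rangle$ for the coefficient of a word $w$ in $u$. Then $I(w)(\xi)=-\langle w,\xi\cdot1\rangle$.

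For $\xi$ of weight one, $p_a(\xi)=\sum_b\xi(a-b)X_b$, with the convention $\xi(0)=0$. By \eqref{eq:special}, $\langle w,\xi\cdot u\rangle=-\langle\partial_\xi w,u\rangle$, where
\[
\partial_\xi w=\sum_{j=0}^m\xi(c_{j+1}-c_j)\bigl(w^{(j)}-w^{(j+1)}\bigr)\qquad\text{for }w=(c_1,\dots,c_m).
\]
Here $c_0=0$ and $c_{m+1}=1$, the word $w^{(j)}$ omits $c_j$, and $w^{(0)}=w^{(m+1)}=0$. Since $\p_S$ is generated in weight one, it suffices to find a space of combinations of nonempty words which contains $\omega_k(\by*\by')$ and is stable under $\partial_\xi$ for all $\xi\in\p_S$ of weight one. We take the span of the nonempty words with constant entries and of the $\omega_l(\by''*\by')$, with $l\ge0$ and $\by''$ marked, that are defined over $U$.

\emph{Stability.} Such a $\xi$ vanishes on $F^\times$, so $\partial_\xi$ kills constant words. Let $\bu$ have marked letter $(\tau x,n)$, and put $\mu=\xi(\tau)$ and $\lambda=\xi(1-\tau x)$. Along the entries up to the last one involving $\tau$, the sum for $\partial_\xi$ telescopes. With $\omega_{-1}=0$, this leaves
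\[
\partial_\xi\omega_l(\bu)=-\mu\,\omega_{l-1}(\bu)+\omega_l(D\bu),\qquad
D\bu=\begin{cases}\mu\,\bu^{\downarrow}&\text{if }n\ge2,\\-\lambda\,\bu^{\leftarrow}+(\lambda-\mu)\,\bu^{\rightarrow}&\text{if }n=1.\end{cases}
\]
The word $\bu^\downarrow$ is obtained by lowering $n$ by one. The words $\bu^\leftarrow$ and $\bu^\rightarrow$ are obtained by deleting the marked letter and multiplying the first coordinate of its left or right neighbour by $\tau x$. If there is no such neighbour, then $\bu^\leftarrow$ is the remaining unmarked word and $\bu^\rightarrow=0$.

It remains to check that $D(\by''*\by')=(D\by'')*\by'$. This is clear if the marked letter of $\by''$ has $n\ge2$. Let $n=1$, and fix a term of the quasi-shuffle of $\by'$ with the unmarked letters of $\by''$. In this term, let $e_0$ and $e_{j+1}$ be the letters containing the neighbours of the marked letter, and let $e_1,\dots,e_j$ be the letters between them. Let $M_i$ be the word in which the first coordinate of $e_i$ is multiplied by $\tau x$, with the above conventions for missing neighbours.

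Inserting the marked letter between $e_i$ and $e_{i+1}$ contributes $-\lambda M_i+(\lambda-\mu)M_{i+1}$, for $0\le i\le j$. Merging it with $e_i$ contributes $\mu M_i$, for $1\le i\le j$. The total is $-\lambda M_0+(\lambda-\mu)M_{j+1}$, which is the corresponding part of $(D\by'')*\by'$.
\end{proof}

\end{document}
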